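# Sharp Gevrey regularity for hypoelliptic equations with fractional Brownian noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the law of the solution to the rough differential equation
$$dX_t=V_0(X_t)\,dt+\sum_{i=1}^m V_i(X_t)\,dB^i_t ,$$
where $B$ is a fractional Brownian motion with Hurst parameter $H\in(1/4,1)$ and the vector fields are real analytic. Hörmander's condition is known to yield a smooth density. We prove that it yields a Gevrey density, of an explicit order. If the brackets of $V_1,\dots,V_m$ of length at most $r\ge2$ span the space, the order is $r(H+\frac12)$, and this is optimal for every $r$ and $H$. In the elliptic case the density is real analytic. The proof extracts independent Gaussian variables from many short time intervals and reduces the problem to a deterministic estimate for averages of flows.

**Contents.** 1. Introduction. 2. Fractional Brownian motion and block decompositions. 3. Main result. 4. Decay for the deterministic averaging problem. 5. Optimality of the exponent. Appendix A. Non-singular loops.

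## 1. Introduction

A differential equation on $\mathbb R^d$ with fractional noise takes the form
$$dX_t=V_0(X_t)\,dt+\sum_{i=1}^m V_i(X_t)\,dB^i_t,\qquad X_0=x_0. \tag{1.1}$$
Here $V_0,\dots,V_m$ are smooth vector fields and $B^1,\dots,B^m$ are independent fractional Brownian motions with Hurst parameter $H\in(1/4,1)$. The equation is understood in the sense of geometric rough paths, up to its explosion time $T_*$. We study the regularity of the measure
$$\nu_t(A)=\mathbb P(t<T_*,\ X_t\in A),\qquad t>0 .$$

For $H=1/2$, this measure solves a parabolic equation, and Hörmander's theorem [13] gives a smooth density under a condition on Lie brackets. For $H\ne1/2$, the solution is not Markov and no such equation is available. Smoothness was proved by Malliavin calculus, by Baudoin and Hairer [1] for $H>1/2$, by Hairer and Pillai [12] for $H>1/3$, and by Cass, Hairer, Litterer and Tindel [5] for $H>1/4$. Existence of a density in the rough regime is due to Cass and Friz [4], and precise local estimates to Geng, Ouyang and Tindel [11].

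These results do not say how much of the analyticity of the coefficients is inherited by the density. To our knowledge, no general regularity result beyond $C^\infty$ was known for any $H\ne1/2$. We answer this question in the scale of Gevrey classes $G^s$, in which $G^1$ is the class of real analytic functions.

Our strategy is to cut a short time window ending at $t$ into many blocks, and to split off from the noise an independent finite-dimensional Gaussian variable in each block. After conditioning on everything else, the localized characteristic function of $X_t$ is given by a product of averaging operators. A positive proportion of them contract high frequencies, and analyticity prevents high frequencies from turning into low ones. We obtain the following.

**Theorem 1.1.** *Let $H\in(1/4,1)$ and $t>0$. Suppose that $V_0,\dots,V_m$ are real analytic in an open set $U$, and that the brackets of $V_1,\dots,V_m$ of length at most $r$ span $\mathbb R^d$ at each point of $U$. Then $\nu_t$ has a density of class $G^s$ in $U$, where*
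$$s=1\quad\text{if } r=1,\qquad s=r\left(H+\tfrac12\right)\quad\text{if } r\ge2 .$$
*For every $H$ and every $r\ge2$, the statement is false with any smaller $s$.*

Theorem 3.2 contains the full statement, which also allows brackets with the drift. No growth condition is imposed on the vector fields. The bracket condition is assumed where the density is examined, as in the theory of hypoelliptic operators, whereas [1, 5, 12] assume it at $x_0$. We do not claim that our exponent is optimal when the drift is needed to span the space.

### 1.1. Relation to sums of squares and random walks

Derridj and Zuily [7] proved that a sum of squares of analytic vector fields of step $r$ is hypoelliptic in $G^r$. This is the exponent of Theorem 1.1 at $H=1/2$. Métivier [16] showed that $\partial_x^2+(x^2+y^2)\partial_y^2$ is not analytic hypoelliptic, and our examples are modelled on his operator.

Several ingredients of the proof have precedents. Fournier and Printems [8] estimate characteristic functions using only a short final time interval. Contraction at high frequencies was used by Bourgain [3] for stationary measures of random walks, and by Lebeau and Michel [14] for hypoelliptic random walks. We also use Nummelin's splitting [17] and a rank argument from control theory in the spirit of Sussmann and Jurdjevic [18].

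### 1.2. Notation

A smooth function $g$ belongs to $G^s(U)$ if on each compact subset of $U$ we have $|\partial^\alpha g|\le A^{|\alpha|+1}(|\alpha|!)^s$ for some $A$ and all $\alpha$. For $s>1$, this class is an algebra containing cutoff functions. Moreover, a compactly supported measure then has a density in $G^s$ exactly when its Fourier transform is $O(e^{-c|\xi|^{1/s}})$ for some $c>0$.

We write $D_r$ for the closed ball of radius $r$ about $0$ in $\mathbb R^d$. For a word $I=(i_1,\dots,i_k)$ in the letters $0,\dots,m$, we put
$$V_{[I]}=[V_{i_1},[V_{i_2},\dots,[V_{i_{k-1}},V_{i_k}]\dots]].$$
We fix a smooth function $\varphi$ that equals $0$ near $(-\infty,0]$ and $1$ near $[1,\infty)$. Positive constants $c,C$ may change from line to line, but never depend on the frequency $\xi$ or on the number of blocks $n$.

### 1.3. The plan

Section 2 collects facts on fractional Brownian motion and constructs the block decomposition. Section 3 states the main result and derives the regularity from a deterministic estimate, which is proved in Section 4. The examples showing optimality are in Section 5. The appendix contains a lemma on signatures.

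## 2. Fractional Brownian motion and block decompositions

### 2.1. Basic facts on fractional Brownian motion and rough flows

We take $B$ to be defined on all of $\mathbb R$. Its Cameron–Martin space $\mathcal H$ consists of the paths with $h(0)=0$ and
$$\|h\|_{\mathcal H}^2=c_H\int_{\mathbb R}|\omega|^{2H-1}|\widehat{h'}(\omega)|^2\,d\omega<\infty .$$
Since $H>1/4$, we can fix $p\in(1/H,4)$ and $q\in[1,p]$ with $1/q<H+1/2$ and $1/p+1/q>1$. We write $\|\mathbf x\|_J$ for the homogeneous $p$-variation norm of a geometric rough path on an interval $J$, and $|h|_{q,J}$ for the $q$-variation of a path. We use the following known results.

**(F1)** The lifts of the dyadic piecewise linear approximations of $B$ converge almost surely to a geometric $p$-rough path $\mathbf B$. It is $H$-self-similar with stationary increments, and $\|\mathbf B\|_{[0,1]}$ has a Gaussian tail. See [6] and [10, Chapter 15].

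**(F2)** The translation $T_h\mathbf x$ of a rough path by $h\in\mathcal H$ is well defined, and
$$|h|_{q,J}\le C|J|^H\|h\|_{\mathcal H},\qquad \|T_h\mathbf x\|_J\le C(\|\mathbf x\|_J+|h|_{q,J}).$$
Almost surely, the lift of $B+h$ equals $T_h\mathbf B$ for all $h\in\mathcal H$. See [9] and [10, Chapters 9 and 15].

**(F3)** Vector fields that are bounded with all their derivatives generate a flow of diffeomorphisms. The flow minus the identity, its inverse minus the identity, and all their derivatives are uniformly bounded in terms of the norm of the driving rough path. They depend continuously on this path, uniformly in the starting point. Smooth paths may be added to the driver as extra components. Smooth parameters are covered by treating them as constant state variables. See [10, Chapters 9–11].

**(F4)** If $\mathbb P(B\in A)\ge1/2$, then $B$ lies in $A+\{\|h\|_{\mathcal H}\le u\}$ outside an event of probability at most $e^{-u^2/2}$. If $A$ is closed, convex and symmetric, $h\in\mathcal H$, and $L$ is a continuous linear functional, then
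$$\mathbb P(B-h\in A)\ge e^{-\|h\|_{\mathcal H}^2/2}\,\mathbb P(B\in A),$$
$$\mathbb P(B\in A,\ |L(B)|\le u)\ge\mathbb P(B\in A)\,\mathbb P(|L(B)|\le u).$$
These are the isoperimetric, shift and Khatri–Šidák inequalities; see [15].

Suppose that the $V_i$ are analytic near a given point. After a translation and a dilation, this point is $0$ and the $V_i$ extend holomorphically to the ball of radius $6$ in $\mathbb C^d$. We multiply them by a real cutoff supported in that ball and equal to $1$ on the ball of radius $5$. The resulting *modified vector fields* on $\mathbb C^d=\mathbb R^{2d}$ are tangent to $\mathbb R^d$. We denote their flow from time $u$ to time $u'$ by $\Phi_{u,u'}$.

**Lemma 2.1.** *There is $\gamma>0$ with the following property. If the driver $\mathbf y$ satisfies $|J|+\|\mathbf y\|_J\le\gamma$, then for $u\le u'$ in $J$ the maps $\Phi_{u,u'}$ and $\Phi_{u,u'}^{-1}$ are within $1/2$ of the identity in $C^1$, preserve $\mathbb R^d$, and are holomorphic in the complex ball of radius $3$.*

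*Proof.* Closeness to the identity follows from (F3). For a smooth driver, the forward and backward trajectories issued from this ball stay where the vector fields are holomorphic, so the maps are holomorphic there. The general case follows by approximating the driver and taking uniform limits. ∎

### 2.2. Independent variables in short blocks

Let $a\in(0,1]$, let $n$ be a large integer, and set
$$\Delta=(a/n)^{1/(2H)},\qquad \delta=\Delta/n,\qquad \varepsilon=\delta^H=\sqrt a\,n^{-H-1/2}, \tag{2.1}$$
$$\theta=\min(1,n^{H-1/2}),\qquad \kappa=\max(1,n^{H-1/2}).$$
We assume $\Delta<t$ and put $t_j=t-\Delta+j\delta$. The *window* $J=[t_0,t]$ is the union of the *blocks* $J_j=[t_{j-1},t_j]$, $1\le j\le n$.

Let $e_1,\dots,e_m$ be the standard basis of $\mathbb R^m$. Fix paths $k_1,\dots,k_M$ such that
$$k_i=\varphi e_i\quad(i\le m),\qquad k_l\in C_c^\infty((0,1);\mathbb R^m)\quad(l>m). \tag{2.2}$$
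They will be chosen in Lemma A.1. For $\zeta\in\mathbb R^M$, let $k_\zeta=\sum_l\zeta^lk_l$. Let $\Theta$ be the linear map that multiplies the first $m$ coordinates by $\theta$. We define
$$h_j(\zeta)(u)=\varepsilon\,k_{\Theta\zeta}\Big(\frac{u-t_{j-1}}\delta\Big).$$
This path vanishes before $J_j$ and is constant after it.

**Lemma 2.2.** *There is $C_0$, independent of $n$ and $a$, such that*
$$\Big\|\sum_jh_j(z_j)\Big\|_{\mathcal H}^2\le C_0\sum_j|z_j|^2\qquad\text{for all } z_j\in\mathbb R^M. \tag{2.3}$$
*On an extension of the probability space we can write*
$$B=B'+\sum_{j=1}^nh_j(\zeta_j),$$
*where $B',\zeta_1,\dots,\zeta_n$ are independent and each $\zeta_j$ has law $N(0,C_0^{-1}\mathrm{Id})$.*

*Proof.* By scaling, we may take $\delta=\varepsilon=1$ in (2.3). The paths with $l>m$ have disjoint supports in different blocks. Their contribution is therefore bounded by $C|z|$ in the Sobolev space $W^{2,2}(\mathbb R)$, and hence in $\mathcal H$.

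The derivative of the remaining contribution is $\theta g$, where $\|g\|_{W^{1,2}}\le C|z|$ and $\|g\|_{L^1}\le C\sqrt n|z|$. The first bound suffices if $H\ge1/2$. If $H<1/2$, splitting the integral at $|\omega|=1/n$ gives
$$\int|\omega|^{2H-1}|\hat g|^2\le Cn^{-2H}\|g\|_{L^1}^2+Cn^{1-2H}\|g\|_{L^2}^2\le C\theta^{-2}|z|^2 .$$
This proves (2.3).

Let $(h_\alpha)$ list the $nM$ paths $h_j(z)$, with $z$ a coordinate vector. Their Gram matrix satisfies $\Gamma\le C_0\mathrm{Id}$. Let $G_\alpha$ be the Gaussian linear functional of $B$ with $\mathbb E[B_uG_\alpha]=h_\alpha(u)$. Set $\zeta=C_0^{-1}G+G'$, where $G'$ is an independent centered Gaussian vector with covariance $C_0^{-1}\mathrm{Id}-C_0^{-2}\Gamma$. Then $\zeta$ has covariance $C_0^{-1}\mathrm{Id}$ and is uncorrelated with $B'=B-\sum_\alpha\zeta_\alpha h_\alpha$. Since all the variables are jointly Gaussian, this gives independence. ∎

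By (F1) and (F2), $B'$ has a lift $\mathbf B'$, which is a measurable function of $B'$.

**Definition 2.3.** Let $\mathbf y$ be a rough path on $J$, and let $v_j(\mathbf y)\in\mathbb R^m$ be its increment over $J_j$. Its *bridge* $\beta_j(\mathbf y)$ is the translation of $\mathbf y|_{J_j}$ by the linear path with increment $-v_j(\mathbf y)$. The block $J_j$ is *$R$-good* for $\mathbf y$ if
$$\|\beta_j(\mathbf y)\|_{J_j}\le R\varepsilon,\qquad |v_j(\mathbf y)|\le R\varepsilon\kappa .$$

**Lemma 2.4.** *There is $R\ge1$, independent of $n$ and $a$, such that with probability at least $1-Ce^{-n}$ we have*
$$\|\mathbf B'\|_J\le R\sqrt a,\qquad\sum_j|\zeta_j|^2\le R^2n,$$
*and at least $n/2$ blocks are $R$-good for $\mathbf B'$.*

*Proof.* The second inequality is a chi-square tail bound. The first then follows from (F1), (F2) and (2.3), because $\sqrt n\Delta^H=\sqrt a$.

For the last assertion we rescale so that $\delta=\varepsilon=1$. We claim that, for $h\in\mathcal H$,
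$$\sum_j\Big(|\beta_j(h)|_{q,J_j}^2+\kappa^{-2}|v_j(h)|^2\Big)\le C\|h\|_{\mathcal H}^2. \tag{2.4}$$
Let $g$ be the part of $h$ with frequencies $|\omega|\ge1$. Then
$$\|g\|_{W^{H+1/2,2}}+\|(h-g)''\|_{L^2}\le C\|h\|_{\mathcal H}.$$
The bridge of $h-g$ on $J_j$ has total variation at most $\|(h-g)''\|_{L^2(J_j)}$. Let $\psi_j$ be translates of a fixed cutoff, with $\psi_j=1$ on $J_j$. By (F2),
$$\sum_j|\beta_j(g)|_{q,J_j}^2\le C\sum_j\|\psi_jg\|^2_{W^{H+1/2,2}}\le C\|g\|_{W^{H+1/2,2}}^2 .$$
The last inequality follows by interpolation between $L^2$ and $W^{2,2}$.

The covariances of the increments $v_i(B)$ and $v_j(B)$ are $O((1+|i-j|)^{2H-2})$, and they vanish for $i\ne j$ if $H=1/2$. The covariance matrix of the $n$ increments thus has norm at most $C\kappa^2$. This norm is the squared norm of the map $h\mapsto(v_j(h))_j$ on $\mathcal H$. Hence (2.4) holds.

Now set
$$\mathcal N(\mathbf y)^2=\sum_j\big(\|\beta_j(\mathbf y)\|_{J_j}^2+\kappa^{-2}|v_j(\mathbf y)|^2\big).$$
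The bridge of $T_h\mathbf y$ is the translation of $\beta_j(\mathbf y)$ by $\beta_j(h)$. Therefore (F2) and (2.4) give
$$\mathcal N(T_h\mathbf y)\le C(\mathcal N(\mathbf y)+\|h\|_{\mathcal H}). \tag{2.5}$$
By stationarity, $\mathbb E\,\mathcal N(\mathbf B)^2\le Cn$. The isoperimetric inequality and (2.5) yield $\mathcal N(\mathbf B)\le C\sqrt n$ with probability at least $1-e^{-n}$. Applying (2.5) with $h=-\sum_jh_j(\zeta_j)$, we get $\mathcal N(\mathbf B')\le C\sqrt n$ with probability at least $1-Ce^{-n}$. On this event, at most $C^2n/R^2$ blocks fail to be $R$-good. ∎

## 3. Main result

We begin with a heuristic explanation of the exponent. Suppose that we aim at a bound $e^{-cn}$ for the characteristic function. The noise must be small in the window outside an event of probability $e^{-cn}$, which forces $\Delta^{2H}\lesssim1/n$. To gain $n$ constant factors, we divide the window into $n$ blocks. In one block the noise has size $\varepsilon\approx n^{-H-1/2}$, and it moves the solution by $\varepsilon^r$ along a bracket of length $r$. This displacement is visible at frequencies $|\xi|\gtrsim\varepsilon^{-r}\approx n^{r(H+1/2)}$.

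The following weights record the same count for general brackets.

**Definition 3.1.** Each of the letters $1,\dots,m$ has weight $H+\frac12$. The letter $0$ has weight $1+\frac1{2H}+(H-\frac12)_+$. The *weight* $w(I)$ of a word is the sum of the weights of its letters.

For $H=1/2$, these are the usual weights $1$ and $2$.

**Theorem 3.2.** *Let $H\in(1/4,1)$ and $t>0$. Let $V_0,\dots,V_m$ be smooth on $\mathbb R^d$ and real analytic near a point $y_0$.*

1. *Let $s>1$. If the vectors $V_{[I]}(y_0)$ with $I\ne(0)$ and $w(I)\le s$ span $\mathbb R^d$, then $\nu_t$ has a density of class $G^s$ near $y_0$.*
2. *If $V_1(y_0),\dots,V_m(y_0)$ span $\mathbb R^d$, then $\nu_t$ has a real analytic density near $y_0$.*

*Remark 3.3.* A word of length at most $r$ without the letter $0$ has weight at most $r(H+\frac12)$, and this number exceeds $1$ for $r\ge2$. Theorem 1.1 therefore follows from Theorem 3.2 and Theorem 5.1 below.

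*Proof of Theorem 3.2 (1).* We normalize $y_0=0$ as in Section 2.1. Dilating further, we find words $I_1,\dots,I_d\ne(0)$ such that
$$w(I_k)\le s,\qquad V_{[I_1]},\dots,V_{[I_d]}\text{ are linearly independent at each point of }D_3. \tag{3.1}$$
Let $\chi\in G^s$ be supported in $D_1$ and equal to $1$ near $0$. Put $f(x)=\chi(x)e^{i\xi\cdot x}$ and $\lambda=|\xi|$. It suffices to show that, for large $\lambda$,
$$\Big|\int f\,d\nu_t\Big|\le Ce^{-c\lambda^{1/s}}. \tag{3.2}$$

We choose the parameters in the following order. Let $N=\lceil4s/3\rceil$, and take $k_1,\dots,k_M$ from Lemma A.1. Take $R$ from Lemma 2.4, and then $\zeta_*$ from Lemma A.1. Fix a smooth probability density $\rho$ supported in the open unit ball about $\zeta_*$. The number $a$ is chosen below. Finally, let $n=\lfloor(\lambda/K)^{1/s}\rfloor$, with $K$ from Theorem 4.1.

The density of $\zeta_j$ dominates $b\rho$ for some $b>0$. We can therefore attach labels $\iota_j\in\{0,1\}$ so that the pairs $(\zeta_j,\iota_j)$ are independent of each other and of $B'$, $\mathbb P(\iota_j=1)=b$, and $\zeta_j$ has density $\rho$ given $\iota_j=1$. Set
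$$\mathcal A=\{j:\ \iota_j=1\text{ and }J_j\text{ is }R\text{-good for }\mathbf B'\}.$$
Let $\mathcal G$ be the $\sigma$-field generated by $B'$, the labels, and the $\zeta_j$ with $j\notin\mathcal A$. Given $\mathcal G$, the remaining $\zeta_j$ are independent with density $\rho$. By Lemma 2.4 and Hoeffding's inequality, the event
$$E=\Big\{\|\mathbf B'\|_J\le R\sqrt a,\quad\sum_{j\notin\mathcal A}|\zeta_j|^2\le R^2n,\quad|\mathcal A|\ge bn/4\Big\}\in\mathcal G$$
has probability at least $1-Ce^{-cn}$.

Let $\mathbf y$ be the translation of $\mathbf B'$ by $\sum_{j\notin\mathcal A}h_j(\zeta_j)$. The blocks in $\mathcal A$ are $R$-good for $\mathbf y$. For $z\in(\operatorname{supp}\rho)^{\mathcal A}$, let $\mathbf y^z$ be the translation of $\mathbf y$ by $\sum_{j\in\mathcal A}h_j(z_j)$. On $E$, (F2) and (2.3) give
$$\|\mathbf y^z\|_J\le C(R+|\zeta_*|+1)\sqrt a$$
for all such $z$, with $C$ independent of $a$. We choose $a$ so that the right-hand side is at most $\gamma/2$. For large $n$ we also have $\Delta\le\gamma/2$.

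By Lemma 2.1, a trajectory of the modified equation that ends in $D_1$ stays in $D_2$ throughout the window. There the modified and original equations agree. Forward and backward uniqueness therefore give, on $E$,
$$\mathbf 1_{t<T_*}f(X_t)=\mathbf 1_{t_0<T_*}f(\Phi_{t_0,t}(X_{t_0})).$$
Since $B=B'$ on $[0,t_0]$, both $\{t_0<T_*\}$ and $X_{t_0}$ are $\mathcal G$-measurable. Theorem 4.1 now shows that, on $E$,
$$\big|\mathbb E[\mathbf 1_{t<T_*}f(X_t)\mid\mathcal G]\big|\le C\lambda\big(e^{-cn}+e^{-c\lambda^{1/s}}\big).$$
As $n\ge c\lambda^{1/s}$, this proves (3.2). ∎

*Proof of Theorem 3.2 (2).* Again let $y_0=0$ and $\lambda=|\xi|$. Set
$$f(x)=\exp\Big(i\xi\cdot(x-y)-\lambda\sum_k(x_k-y_k)^2\Big).$$
We use the FBI criterion [2, Chapter V]: a compactly supported distribution is analytic near $0$ if its pairing with $f$ is $O(e^{-c\lambda})$, uniformly for $y$ near $0$ and for all $\xi$. It applies to $\nu_t$, since cutting off a finite measure away from $0$ changes this pairing by $O(e^{-c\lambda})$.

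Take the window $J=[t_0,t]$ of length $\Delta=\lambda^{-1/(2H)}$. Choose $v\in\mathbb R^m$ with $\sum_iv^iV_i(0)=\xi/\lambda$ and $c\le|v|\le C$. Let $h(u)=v\,\varphi((u-t_0)/\Delta)$. We can write $B=B'+\zeta h$, where $\zeta$ is a centered Gaussian variable independent of $B'$. Its variance $\|h\|_{\mathcal H}^{-2}$ is comparable to $1/\lambda$.

For $z\in\mathbb C$, let $\Phi^z$ be the flow over $J$ of the modified equation driven by $\mathbf B'$, with the additional term $z\sum_iV_i\,dh^i$. If the drift and $\mathbf B'$ are removed, then $\partial_z\Phi^z(0)=\xi/\lambda$ at $z=0$. By (F3) and the proof of Lemma 2.1, there are $r_0,\gamma_1\in(0,1)$ such that the following holds whenever $\Delta+\|\mathbf B'\|_J\le\gamma_1$ and $|z|\le2\gamma_1$. The flows over all subintervals of $J$ move points by at most $r_0/2$, and for $x\in D_{r_0}$ the map $z\mapsto\Phi^z(x)$ is holomorphic with
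$$|\partial_z\Phi^z(x)-\xi/\lambda|\le\tfrac12. \tag{3.3}$$

By (F1) and (F2), we have $\Delta+\|\mathbf B'\|_J\le\gamma_1$ and $|\zeta|\le\gamma_1$ outside an event of probability $Ce^{-c\lambda}$, which we discard. Let $|y|\le r_0/4$. If $|X_{t_0}|>r_0$ and $t<T_*$, then $|X_t|>r_0/2$ by backward uniqueness, so $|f(X_t)|\le e^{-c\lambda}$. Conditioning on $B'$, we are left with
$$\int_{-\gamma_1}^{\gamma_1}f(\Phi^z(x))\,g(z)\,dz,\qquad x\in D_{r_0},$$
where $g$ is the density of $\zeta$.

For $z=z_1+iz_2$ with $|z_1|\le\gamma_1$ and $0\le z_2\le\gamma_1$, (3.3) gives
$$\xi\cdot\operatorname{Im}\Phi^z(x)\ge\lambda z_2/2,\qquad|\operatorname{Im}\Phi^z(x)|\le2z_2 .$$
The integrand is therefore bounded by
$$C\sqrt\lambda\,\exp\big(-\lambda z_2/2+C\lambda z_2^2-c\lambda z_1^2\big).$$
Replace the segment by the other three sides of a rectangle of small fixed height above it. The integrand is $O(e^{-c\lambda})$ on each of these sides. ∎

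## 4. Decay for the deterministic averaging problem

This section supplies the estimate used for part (1). We keep (3.1), the function $f=\chi e^{i\xi\cdot x}$ with $\lambda=|\xi|$, and the parameters $N,k_l,R,\zeta_*,\rho,a$ from that proof. All vector fields are the modified ones. Constants may depend on these data, but not on the rough path.

**Theorem 4.1.** *There are $K,C,c,n_0>0$ with the following property. Let $n\ge n_0$ and $\lambda\ge Kn^s$. Let $\mathbf y$ be a geometric $p$-rough path on $J$, and let $\mathcal A$ index a set of $R$-good blocks. For $z\in(\operatorname{supp}\rho)^{\mathcal A}$, let $\mathbf y^z$ be the translation of $\mathbf y$ by $\sum_{j\in\mathcal A}h_j(z_j)$, and let $\Phi^z$ be its flow. If $\Delta+\|\mathbf y^z\|_J\le\gamma$ for all such $z$, then*
$$\sup_{x\in\mathbb R^d}\Big|\int f(\Phi^z_{t_0,t}(x))\prod_{j\in\mathcal A}\rho(z_j)\,dz_j\Big|\le C\lambda\big(e^{-c|\mathcal A|}+e^{-c\lambda^{1/s}}\big).$$

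We work under these hypotheses for the rest of the section. By Lemma 2.1, composition with any $\Phi^z_{u,u'}$ has norm at most $C$ on $L^2(\mathbb R^d)$.

### 4.1. Bounds for low and high frequencies

Let $P$ be the Fourier projection onto $\{|\eta|\le\lambda/4\}$. The first lemma shows that the flow creates almost no low frequencies.

**Lemma 4.2.** *For all $u\in J$ and all $z$, we have $\|P(f\circ\Phi^z_{u,t})\|_{L^2}\le Ce^{-c\lambda^{1/s}}$.*

*Proof.* Let $\Psi=(\Phi^z_{u,t})^{-1}$. The Fourier transform of $f\circ\Phi^z_{u,t}$ at $\eta$ equals $\int\chi g$, where
$$g(y)=e^{i(\xi\cdot y-\eta\cdot\Psi(y))}\det D\Psi(y).$$
Put $\xi_0=\xi/\lambda$. For $y\in D_1$ and $\tau\in[0,1]$, Lemma 2.1 gives $|\operatorname{Im}\Psi(y+i\tau\xi_0)|\le2\tau$. Hence, if $|\eta|\le\lambda/4$,
$$|g(y+i\tau\xi_0)|\le Ce^{-\tau\lambda/2}.$$
Let $\partial=i\xi_0\cdot\nabla$ and $\chi_\tau=\sum_{k<L}\tau^k\partial^k\chi/k!$. Since $g$ is holomorphic, an integration by parts gives
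$$\frac d{d\tau}\int\chi_\tau(y)g(y+i\tau\xi_0)\,dy=-\frac{\tau^{L-1}}{(L-1)!}\int\partial^L\chi(y)\,g(y+i\tau\xi_0)\,dy .$$
We integrate over $\tau\in[0,1]$ and use $|\partial^k\chi|\le A^{k+1}(k!)^s$. The result is
$$\Big|\int\chi g\Big|\le Ce^{-\lambda/2+CL\log(L+1)}+C\big(2AL^s/\lambda\big)^L .$$
Take $L=\lfloor(\lambda/(2eA))^{1/s}\rfloor$. Since $s>1$, both terms are $O(e^{-c\lambda^{1/s}})$. Plancherel's theorem finishes the proof. ∎

The second lemma shows that a good block contracts frequencies much larger than $n^s$.

**Lemma 4.3.** *Let $j\in\mathcal A$, and let $\Phi^\zeta$ be the flow over $J_j$ when $z_j=\zeta$. Set $Q_jg=\int g\circ\Phi^\zeta\,\rho(\zeta)\,d\zeta$. If $n_0$ is large enough, then every smooth $F\in L^2(\mathbb R^d;\mathbb C^d)$ satisfies*
$$\|Q_j\operatorname{div}F\|_{L^2(D_3)}\le Cn^s\|F\|_{L^2}.$$

*Proof.* *Step 1. Expanding the flow.* Rescale $J_j$ to $[0,1]$. Let $\mathbf x$ be the bridge $\beta_j(\mathbf y)$ dilated by $1/\varepsilon$, so that $\|\mathbf x\|_{[0,1]}\le R$, and let $v=v_j(\mathbf y)$. Then $\Phi^\zeta$ is the time-one map of
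$$dY=W_0(Y)\,du+\sum_{i=1}^mW_i(Y)\,d(x+k_{\Theta\zeta})^i,$$
where
$$W_0=\delta V_0+\sum_{i=1}^mv^iV_i,\qquad W_i=\varepsilon V_i .$$
Put $\mu=n^{-3/4}$. By (2.1), we have $\delta\le\mu$ and $\varepsilon\kappa\le\mu$. Thus $W_i=\mu\widetilde W_i$, with $\widetilde W_i$ uniformly bounded in every $C^k$.

We use the truncated tensor algebra, the subspace $\mathfrak n$ and the signature $S(\zeta)$ from Appendix A. Let $\pi$ be the linear map sending a word $e_{i_1}\cdots e_{i_k}$ to the differential operator $W_{i_1}\cdots W_{i_k}$. Then
$$\Phi^\zeta=\pi(S(\Theta\zeta))\,\mathrm{id}+O(\mu^{N+1}), \tag{4.1}$$
uniformly in space, and the same bound holds for the first two $\zeta$-derivatives of the remainder.

To see this, keep the $\widetilde W_i$ fixed and regard $\mu$ and $\zeta$ as parameters. By (F3), the solution is smooth in these parameters, with uniformly bounded derivatives. Formula (4.1) is its Taylor expansion at $\mu=0$. The coefficients are identified by iterating the equation when $\mathbf x$ is smooth, and by continuity in general.

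*Step 2. Moving along the brackets.* Set
$$\bar e_0=\kappa^{-1}\Big(e_0-\varepsilon^{-1}\sum_{i=1}^mv^ie_i\Big),\qquad\bar e_i=e_i\quad(i\ge1).$$
These elements are bounded because the block is good, and $\pi(\bar e_0)=(\delta/\kappa)V_0$. The weights in Definition 3.1 are exactly the exponents of $1/n$ in $\varepsilon$ and in $\delta/\kappa$. Consequently, the bracket $\bar e_{[I_k]}\in\mathfrak n$ satisfies
$$\pi(\bar e_{[I_k]})=c_kn^{-w(I_k)}V_{[I_k]},$$
where $c_k>0$ is independent of $n$. Here the length of $I_k$ is at most $N$, since every letter has weight greater than $3/4$. The element
$$\ell_k=c_k^{-1}n^{w(I_k)-s}\,\bar e_{[I_k]}$$
is therefore bounded, and $\pi(\ell_k)=n^{-s}V_{[I_k]}$.

Lemma A.1 gives a vector field $\widetilde Z_k$ on the unit ball about $\zeta_*$, bounded in $C^1$, with $\widetilde Z_kS=\ell_kS$. The first level of this identity shows that the first $m$ components of $\widetilde Z_k$ are the coefficients of $e_1,\dots,e_m$ in $\ell_k$. These constants vanish unless $I_k$ has length one. In that case they are $O(n^{H+1/2-s})$, which is $O(\theta)$ because $s\ge\max(1,H+\frac12)$.

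Since $\Theta\zeta_*=\zeta_*$, the map $\Theta$ sends the ball into itself. It follows that $Z_k(\zeta)=\Theta^{-1}\widetilde Z_k(\Theta\zeta)$ is bounded in $C^1$ and satisfies $Z_k(S\circ\Theta)=\ell_k\,(S\circ\Theta)$.

Apply $Z_k$ to (4.1). The map $\pi$ is multiplicative up to words of length greater than $N$, which contribute $O(\mu^{N+1})$. Since $\mu^N\le n^{-s}$, we obtain
$$Z_k\Phi^\zeta=\pi(\ell_k)\,\pi(S(\Theta\zeta))\,\mathrm{id}+O(\mu^{N+1})=n^{-s}\big(V_{[I_k]}+O(\mu)\big). \tag{4.2}$$
The error bounds also hold after one differentiation in $\zeta$.

*Step 3. Integrating by parts.* By (3.1) and (4.2), for $x\in D_3$ and large $n$, the matrix with columns $n^sZ_k\Phi^\zeta(x)$ is invertible. Its inverse $(b_{kl}(\zeta,x))$ is bounded together with its first $\zeta$-derivatives. The chain rule gives
$$(\operatorname{div}F)(\Phi^\zeta(x))=n^s\sum_{k,l}b_{kl}(\zeta,x)\,Z_k\big[F_l(\Phi^\zeta(x))\big].$$
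Multiplying by $\rho$ and integrating by parts in $\zeta$, we find
$$|Q_j\operatorname{div}F(x)|\le Cn^s\int_{\operatorname{supp}\rho}|F(\Phi^\zeta(x))|\,d\zeta .$$
The claim follows from Minkowski's inequality. ∎

### 4.2. Proof of Theorem 4.1

*Step 1. The recursion.* For $0\le j\le n$, define
$$g_j(x)=\int f(\Phi^z_{t_j,t}(x))\prod_{i\in\mathcal A}\rho(z_i)\,dz_i .$$
We have to bound $\|g_0\|_\infty$. By Lemma 2.1, each $g_j$ is smooth, supported in $D_2$, bounded by $C$, and $C\lambda$-Lipschitz. By Lemma 4.2,
$$\|Pg_j\|_{L^2}\le Ce^{-c\lambda^{1/s}}. \tag{4.3}$$
The variable $z_j$ affects only the flow over $J_j$. Hence $g_{j-1}=Q_jg_j$ for $j\in\mathcal A$. If $i\le j$ and $\mathcal A$ contains none of $i+1,\dots,j$, then $g_i$ is the composition of $g_j$ with a single flow map. In this case
$$\|g_i\|_{L^2}\le C_1\|g_j\|_{L^2}, \tag{4.4}$$
with $C_1$ independent of $j-i$.

*Step 2. Contraction.* Let $j\in\mathcal A$. Write $g_j=Pg_j+\operatorname{div}F$, where
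$$\widehat F(\eta)=-i\eta|\eta|^{-2}\,\mathbf 1_{|\eta|>\lambda/4}\,\hat g_j(\eta).$$
Then $\|F\|_{L^2}\le4\lambda^{-1}\|g_j\|_{L^2}$. Since $g_{j-1}$ is supported in $D_2$, Lemma 4.3 and (4.3) yield
$$\|g_{j-1}\|_{L^2}\le C_2\,\frac{n^s}\lambda\,\|g_j\|_{L^2}+Ce^{-c\lambda^{1/s}}. \tag{4.5}$$
Choose $K=2C_1C_2$. Alternating (4.4) and (4.5), and summing a geometric series, we get
$$\|g_0\|_{L^2}\le C\big(2^{-|\mathcal A|}+e^{-c\lambda^{1/s}}\big).$$

*Step 3. The pointwise bound.* A Lipschitz function $g\in L^2(\mathbb R^d)$ satisfies
$$\|g\|_\infty\le C\operatorname{Lip}(g)^{d/(d+2)}\|g\|_{L^2}^{2/(d+2)} .$$
Applying this to $g_0$ proves the theorem. ∎

## 5. Optimality of the exponent

Let $r\ge2$. On $\mathbb R^r$, with coordinates $(x_1,\dots,x_{r-1},y)$, consider
$$V_0=0,\qquad V_i=\partial_{x_i}\quad(1\le i<r),\qquad V_r=x_1\cdots x_{r-1}\,\partial_y,\qquad V_{r+1}=y\,\partial_y. \tag{5.1}$$
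Since $V_{[(1,\dots,r)]}=\partial_y$, the brackets of length at most $r$ span everywhere.

**Theorem 5.1.** *Let $H\in(1/4,1)$ and $x_0=0$. For the system (5.1), the density of $\nu_1$ is not of class $G^\sigma$ near the origin for any $\sigma<r(H+\frac12)$.*

*Proof.* Fix $\alpha$ with $\max(0,\frac12-H)<\alpha<H$.

*Step 1. A variance bound.* The Wiener integral of a deterministic function $g$ against $B^r$ has variance
$$\|g\|_*^2=c'_H\int|\omega|^{1-2H}|\hat g(\omega)|^2\,d\omega .$$
Suppose that $g$ is supported in an interval of length $\Delta$, divided into blocks of length $\delta$. Suppose also that $|g|\le A$, and that $|g(u)-g(u')|\le A(|u-u'|/\delta)^\alpha$ within each block. If $H>1/2$, assume in addition that $g$ has mean zero on each block. Then
$$\|g\|_*^2\le CA^2\Delta\,\delta^{2H-1}. \tag{5.2}$$

For $H=1/2$ this is clear. For $H<1/2$, it follows from
$$\|g\|_*^2=C\int_0^\infty\|g(\cdot+u)-g\|_{L^2}^2\,u^{2H-2}\,du$$
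and $\|g(\cdot+u)-g\|_{L^2}^2\le CA^2\Delta\min(1,(u/\delta)^{2\alpha})$. For $H>1/2$, the primitive of $g$ is supported in the same interval and bounded by $A\delta$. The bound then follows from $|\omega|^{1-2H}\le\delta^{2H-1}(1+(\delta\omega)^{-2})$.

For $H\ge1/2$, the increments of $B^r$ are nonnegatively correlated. Thus every bounded $g$ supported in an interval of length $\Delta$ satisfies
$$\|g\|_*\le\Delta^H\|g\|_\infty. \tag{5.3}$$

*Step 2. The conditional law.* The system is triangular and does not explode. At time $1$ its solution is $(B_1^1,\dots,B_1^{r-1},Y)$, where
$$Y=\int_0^1G_u\,dB^r_u,\qquad G_u=e^{B_1^{r+1}-B_u^{r+1}}\,B_u^1\cdots B_u^{r-1}.$$
Given the components other than $B^r$, the variable $Y$ is centered Gaussian with variance $\Sigma^2=\|G\mathbf 1_{[0,1]}\|_*^2$.

Indeed, consider the dyadic piecewise linear approximation of the driver, and let $G^{(k)}$ be the corresponding integrand. The approximation of $Y$ is then the Wiener integral of the averages of $G^{(k)}$ over the dyadic intervals. We have $G^{(k)}\to G$ in $C^\alpha$ almost surely. By (5.2) and (5.3), these averages converge to $G\mathbf 1_{[0,1]}$ in the norm $\|\cdot\|_*$.

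*Step 3. An event on which the variance is small.* Use the window and blocks of (2.1), with $t=a=1$. Put $\Lambda=(\log n)^2$ and
$$h(u)=-\Lambda\,\varphi_1((u-1)/\Delta),$$
where $\varphi_1\in C_c^\infty((-1,1))$ and $0\le\varphi_1\le1=\varphi_1(0)$. Then $\|h\|_{\mathcal H}^2=C\Lambda^2n$. Choose $L$ so that $\mathbb P(\|B^1\|_{C^\alpha[0,1]}\le L)\ge1/2$. Let $E_n$ be the event on which

- $\|B^{r+1}-h\|_{C^\alpha[0,1]}\le L$;
- $\|B^i\|_{C^\alpha[0,1]}\le L$ and $|B^i_{t_j}|\le\delta^\alpha$ for $1\le i<r$ and $0\le j\le n$;
- $\big|\int_{J_j}G_u\,du\big|\le\delta^{\alpha(r-1)+1}/n$ for $1\le j\le n$.

The first condition has probability at least $\frac12e^{-C\Lambda^2n}$, by the shift inequality. Under it, the exponential factor in $G$ is bounded by $C$ on $[0,1]$.

We next impose the conditions on $B^2,\dots,B^{r-1}$, and then condition on these paths and on $B^{r+1}$. The integrals in the third condition become linear functionals of $B^1$ with bounded variances. Every constraint on a value $B^i_{t_j}$ or on an integral thus has probability at least $n^{-C}$. There are $O(n)$ such constraints, so the Khatri–Šidák inequality gives
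$$\mathbb P(E_n)\ge\exp\big(-Cn(\log n)^4\big). \tag{5.4}$$

On $E_n$, the $C^\alpha$ norm of $G$ on $[0,t_0]$ is at most $Ce^{-\Lambda}$. By (5.2) or (5.3), this interval contributes at most $Ce^{-\Lambda}$ to $\Sigma$, which is smaller than any power of $1/n$.

In the window we have $|B^i|\le C\delta^\alpha$ for $i<r$. Over a distance $u\le\delta$, the exponential factor changes by at most $C(u^\alpha+\Lambda u/\Delta)\le C(u/\delta)^\alpha$. Hence $G\mathbf 1_J$ satisfies the size and Hölder conditions of Step 1 with $A=C\delta^{\alpha(r-1)}$.

If $H\le1/2$, we apply (5.2) directly. If $H>1/2$, we first subtract the block averages. They are bounded by $\delta^{\alpha(r-1)}/n$, and we estimate their contribution by (5.3). In both cases,
$$\Sigma^2\le Cn\,\delta^{2\alpha(r-1)+2H}\le Cn\,\delta^{2\alpha r}\qquad\text{on }E_n. \tag{5.5}$$

*Step 4. Localization.* Suppose that the density is of class $G^\sigma$ near the origin. We may assume $\sigma>1$. Let $\chi\ge0$ be a $G^\sigma$ cutoff on $\mathbb R^{r-1}$ with small support, equal to $1$ near $0$. Let $\psi=\psi_0*\psi_0$, where $\psi_0\in G^\sigma(\mathbb R)$ is even, nonnegative, nonzero and has small support. Then $\hat\psi\ge0$ and $\hat\psi(0)>0$. Our assumption implies
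$$\mathcal I(\lambda):=\mathbb E\big[\chi(B_1^1,\dots,B_1^{r-1})\,\psi(Y)\,e^{i\lambda Y}\big]=O\big(e^{-c\lambda^{1/\sigma}}\big).$$
On the other hand, Step 2 and Fourier inversion give, for $\lambda\ge1$,
$$\mathcal I(\lambda)=\frac1{2\pi}\,\mathbb E\Big[\chi\int\hat\psi(\eta)\,e^{-(\lambda+\eta)^2\Sigma^2/2}\,d\eta\Big]\ge c\,\mathbb E\big[\chi\,e^{-\lambda^2\Sigma^2/2}\big].$$
Here we restricted the integral to $\eta\in[-1,0]$.

For large $n$ we have $\chi=1$ on $E_n$. Take
$$\lambda=\delta^{-\alpha r}=n^{(\alpha/H)\,r(H+1/2)}.$$
By (5.4) and (5.5), $\mathcal I(\lambda)\ge\exp(-Cn(\log n)^4)$. Comparing the two bounds as $n\to\infty$ yields $\sigma\ge(\alpha/H)\,r(H+\frac12)$. It remains to let $\alpha\uparrow H$. ∎

## Appendix A. Non-singular loops

Fix $N\ge1$, and consider the tensor algebra on $e_0,\dots,e_m$, truncated above level $N$. Let $\mathfrak n$ be the span of $e_1,\dots,e_m$ and of all brackets of length at least two. This is the ideal generated by $e_1,\dots,e_m$ in the free nilpotent Lie algebra.

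For a geometric $p$-rough path $\mathbf x$ on $[0,1]$, let $S(\zeta)$ be the truncated signature, that is, the collection of iterated integrals, of the path
$$u\mapsto(u,\ x_u+k_\zeta(u)).$$
It is a polynomial in $\zeta$. Its coefficients depend continuously on $\mathbf x$ and are bounded in terms of $\|\mathbf x\|_{[0,1]}$; see [10, Chapter 9].

**Lemma A.1.** *There are paths $k_1,\dots,k_M$ as in (2.2), depending only on $m$ and $N$, with the following property. For every $R\ge1$ there are $\zeta_*\in\{0\}^m\times\mathbb R^{M-m}$ and $C$ such that, if $\|\mathbf x\|_{[0,1]}\le R$ and $\ell\in\mathfrak n$, then some smooth vector field $Z$ on the ball $|\zeta-\zeta_*|\le1$ satisfies*
$$ZS=\ell S,\qquad\|Z\|_{C^1}\le C|\ell| .$$

*Proof.* Call $h\in C_c^\infty((0,T);\mathbb R^m)$ a loop of duration $T$. Let $S^h_u$ be the signature of $u'\mapsto(u',h_{u'})$ on $[0,u]$, and set
$$E(h)=\operatorname{span}\{S^h_u\,e_i\,(S^h_u)^{-1}:\ 0\le u\le T,\ 1\le i\le m\}\subset\mathfrak n .$$

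We first show that the sum $E_\infty$ of all the spaces $E(h)$ is $\mathfrak n$. Any smooth path vanishing near time $0$ extends to a loop. By approximation, $E_\infty$ contains $ge_ig^{-1}$ whenever
$$g=\exp(u_1(e_0+b_1))\cdots\exp(u_k(e_0+b_k)),\qquad u_j\ge0,\quad b_j\in\mathbb R^m .$$
Differentiating at $u_1=\dots=u_k=0$ shows that it contains $\operatorname{ad}(e_0+b_1)\cdots\operatorname{ad}(e_0+b_k)e_i$. These elements span $\mathfrak n$.

Choose a loop $h$, of some duration $T$, for which $\dim E(h)$ is maximal. Its concatenation with any loop $\tilde h$ has the space
$$E(h)+S^h_T\,E(\tilde h)\,(S^h_T)^{-1}.$$
By maximality, $E(h)$ contains $S^h_TE_\infty(S^h_T)^{-1}=\mathfrak n$. Rescaling time, we may assume $T=1$.

The derivative of $S^h_1$ in a direction $k$ equals
$$\Big(\sum_{i=1}^m\int_0^1S^h_u\,e_i\,(S^h_u)^{-1}\,dk^i_u\Big)S^h_1 .$$
As $k'$ ranges over $C_c^\infty((0,1);\mathbb R^m)$, the factor in parentheses ranges over $E(h)=\mathfrak n$. Finitely many directions suffice to span $\mathfrak n$. Each of them, normalized by $k(0)=0$, is the sum of a loop and a linear combination of the $\varphi e_i$. We take these loops, together with $h$, as $k_{m+1},\dots,k_M$. Then $h=k_{\zeta_0}$ for some $\zeta_0\in\{0\}^m\times\mathbb R^{M-m}$.

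For any $\mathbf x$, the linear map $\Omega(\zeta)=dS(\zeta)\,S(\zeta)^{-1}$ takes values in $\mathfrak n$, because $S$ takes values in the free nilpotent group and its $e_0$-coefficient is constant. We have shown that $\Omega$ is onto $\mathfrak n$ at $\mathbf x=0$, $\zeta=\zeta_0$. By continuity, it is uniformly onto for $\|\mathbf x\|_{[0,1]}\le\gamma_2$ and $|\zeta-\zeta_0|\le\gamma_2$, for some $\gamma_2>0$.

Set $L=R/\gamma_2$ and $\zeta_*=L\zeta_0$. Apply the automorphism that fixes $e_0$ and multiplies $e_1,\dots,e_m$ by $L$. It shows that $\Omega$ is uniformly onto for $\|\mathbf x\|_{[0,1]}\le R$ and $|\zeta-\zeta_*|\le1$. The vector field $Z=\Omega^*(\Omega\Omega^*)^{-1}\ell$ has the required properties. ∎
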